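# The optimal big denominators theorem, and a convergent Chern–Moser normal form in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stolovitch proved that a formal normal form converges if the inverse of the cohomological operator gains, uniformly in the degree, as many derivatives as the nonlinear terms lose. We determine exactly how far this uniformity may fail. The answer is an explicit condition of Bruno type, which is necessary and sufficient and allows small divisors. Our theorem also covers quasi-homogeneous systems of mixed order. We use it to construct an explicit convergent normal form for all real-analytic Levi-nondegenerate CR submanifolds of any codimension. The best previous general result on that problem, due to Lamel and Stolovitch, was conditional.

## 1. Results

### 1.1 The equation

We use real or complex power series in $x=(x_1,\dots,x_n)$. Give $x_k$ a positive integer weight $\rho_k$, put $\langle\alpha\rangle=\sum\rho_k\alpha_k$, and let $f^{[k]}$ be the part of $f$ of weight $k$.

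The norm of a polynomial is either the sum of the moduli of its coefficients, or the sum of the Bombieri norms $(\sum_{|\alpha|=k}|f_\alpha|^2\alpha!/k!)^{1/2}$ of its homogeneous parts. In both cases [S, Lemma 4.2 and Remark 4.3],
$$\|fg\|\le\|f\|\,\|g\|,\qquad \|\partial_kf\|\le(\deg f)\,\|f\|,$$
and a series converges if and only if $\|f^{[k]}\|\le C^{k+1}$ for some $C$.

Fix integers $\delta_j,q_l$ and nonnegative integers $m_j,\sigma_l$. For an unknown $F=(F_1,\dots,F_r)$, consider finitely many expressions
$$T_l(F)=W_l\big(x,(\partial^\alpha F_j)_{|\alpha|\le m_j-\sigma_l}\big).$$
Such mixed orders go back to Douglis and Nirenberg [DN]. The parts of *index* $i$ are
$$F_{(i)}=\big(F_j^{[i+\delta_j]}\big)_j,\qquad T_{(i)}=\big(T_l^{[i+q_l]}\big)_l .$$

Fix $i_0\ge0$, and let $\mathcal F$ be the affine space of formal $F$ with prescribed parts of index at most $i_0$. We make two assumptions.

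* Each derivative occurring in $T$ has the same value at $0$ for all $F\in\mathcal F$, and $W$ is analytic near the corresponding point.
* $T$ is *triangular*: on $\mathcal F$, the part $T(F)_{(i)}$ depends only on the $F_{(k)}$ with $k<i$.

Given linear maps $R^i=(R^i_{jl})$, the equation
$$F_{(i)}=R^i\,T(F)_{(i)}\qquad(i>i_0)\tag{1}$$
has a unique solution in $\mathcal F$. A *loss sequence* for (1) is a sequence $\omega_i\ge1$, $i\geq1$, such that
$$\|R^i_{jl}\|\le \frac{\omega_i}{i^{\,m_j-\sigma_l}}\qquad(i>i_0).$$

### 1.2 What was known

Stolovitch's equation $\mathcal S(F)=\pi\mathcal T(F)$ is solved by (1) with $R=\mathcal S^{-1}\pi$ and
$$\rho_k=1,\quad \delta_j=m_j,\quad q_l=q\geq 0,\quad \sigma_l=0,\quad i_0=0,$$
the prescribed parts being zero. Triangularity is his hypothesis that $\mathcal T$ strictly increases the order by $q$. Under an additional "regularity" hypothesis he proved the following.

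* If $\omega$ is **bounded**, then $F$ converges [S, Theorems 2.13 and 3.6].
* If $\omega_i=Ci^s$ and all $m_j$ are equal, then $F$ is $s$-Gevrey [S, Theorem 5.2].

Lamel and Stolovitch use a variant of the first statement [LS, Appendix B]. Olver, Sabzevari and Valiquette [OSV] prove convergence by a different method, for moving-frame normal forms of suitably nonsingular submanifolds. I know of no convergence theorem for the general equation (1) with unbounded losses.

### 1.3 The optimal condition

For a finite set $A$ of positive integers, let $N_j(A)$ be the number of intervals
$$[\,l2^j,(l+1)2^j),\qquad l\ge1,$$
that meet $A$. The interval with $l=0$ is not counted.

**Condition (B).** There are numbers $\Omega_j\ge1$ with $\sum_{j\ge0}2^{-j}\log\Omega_j<\infty$ such that
$$\prod_{i\in A}\omega_i\le\prod_{j\ge0}\Omega_j^{N_j(A)}\qquad\text{for every finite }A.$$

Define also
$$\Gamma_\omega(1)=\omega_1,\qquad \Gamma_\omega(N)=\omega_N\max_{0<p<N}\Gamma_\omega(p)\Gamma_\omega(N-p).$$

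**Theorem A.** *Let $F$ solve (1), with loss sequence $\omega$.*

*(a) If $\omega$ satisfies (B), then $F$ converges. More generally, if $\omega_i\le i^s\eta_i$, where $s\ge0$ and $\eta\geq1$ satisfies (B), then $\|F_{(i)}\|\le C^i(i!)^s$ for $i\geq1$.*

*(b) For arbitrary $\omega$,*
$$\|F_{(N+\kappa)}\|\le C^N\,\Gamma_{\omega'}(N)\qquad(N\ge1),$$
*where $\omega'_N=\omega_{N+\kappa}$. The integer $\kappa\ge0$ depends only on $\rho,\delta,q,m,\sigma$. In Stolovitch's setting $\kappa=q$.*

*(c) Conversely, there are a classification problem as in [S, Theorem 2.13], with $n=m=1$ and $q=0$, and a polynomial object in it, with the following property. For every sequence $\omega_i\geq1$, some choice of formal normal form has*
$$\frac{\omega_i}{i}\le\|R^i\|\le\frac{4\omega_i}{i}\qquad\text{and}\qquad\|F_{(N)}\|\ge\frac{\Gamma_\omega(N)}{N+1}.$$
*If $\omega$ fails (B), both the normalizing transformation and the normal form diverge.*

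Thus **Stolovitch's main theorems remain true with the constant $C$ replaced by a sequence $\omega_i\geq1$ if and only if $\omega$ satisfies (B)**. No regularity hypothesis is needed. Necessity here concerns hypotheses on the norms of the $R^i$; a particular equation may converge for other reasons.

Condition (B) holds, for example, for $\omega_i=1/\operatorname{dist}(i\theta,\mathbb Z)$ whenever $\theta$ is a Bruno number. Such a sequence need not even be polynomially bounded.

### 1.4 CR submanifolds of arbitrary codimension

Here and in Section 4, $i=\sqrt{-1}$. Let $z\in\mathbb C^n$ have weight 1 and $w=u+iv\in\mathbb C^d$ have weight 2. Let $Q(z,\bar z)$ be an $\mathbb R^d$-valued Hermitian form whose components are linearly independent and have no common kernel.

Let $\mathcal P$ be the space of formal $\mathbb R^d$-valued series $\Phi(z,\bar z,u)$ whose terms have weight at least 3, and put
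$$M_\Phi=\{v=Q+\Phi\}.$$
Every Levi-nondegenerate germ, in the sense of [B, LS], has this form. Let $\mathcal G$ be the group of formal holomorphic maps $H=(z+f,w+g)$, with $f$ of weight at least 2 and $g$ of weight at least 3.

Write $\Phi_{kl}$ for the part of bidegree $(k,l)$ in $(z,\bar z)$, and $f_k,g_k$ for the parts of degree $k$ in $z$. Following [B, LS], set
$$Kf=Q(f,\bar z),\qquad\Delta=\sum_jQ_j(z,\bar z)\,\partial_{u_j},\qquad L(f,g)=\operatorname{Re}\big(e^{i\Delta}(2Kf+ig)\big),$$
where $f,g$ are evaluated at $(z,u)$. Adjoints refer to the Fischer product, in which the monomials $z^a\bar z^bu^c$ are orthogonal with squared norm $a!\,b!\,c!$.

Let $\mathcal N\subset\mathcal P$ be defined by
$$\begin{aligned}
&\text{(N1)}&&\Phi_{k0}=0\quad(k\ge0),\\
&\text{(N2)}&&K^*\Phi_{k1}=0\quad(k\ge2),\\
&\text{(N3)}&&K^*\Delta^*(\Phi_{22}+i\Delta\Phi_{11})=0,\\
&\text{(N4)}&&K^*\Delta^{*2}(\Phi_{23}+i\Delta\Phi_{12})=0,\\
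&\text{(N5)}&&\Delta^{*3}(\Phi_{33}+\tfrac12\Delta^2\Phi_{11})=0.
\end{aligned}$$

**Theorem B.** *Let $\tilde\Phi\in\mathcal P$ be convergent. There exist $H\in\mathcal G$ and $\Phi\in\mathcal N$ with $H(M_\Phi)=M_{\tilde\Phi}$, and every such pair $(H,\Phi)$ converges.*

*Moreover, $\mathcal N$ contains a graded subspace $\mathcal N_0$ of finite codimension, depending only on $Q$, such that $\mathcal P=\mathcal N_0\oplus\operatorname{im}L$. The normalizing maps with $\Phi\in\mathcal N_0$ are parametrized by the finite-dimensional space $\ker L$. For $d=1$ and $Q=\sum\pm|z_j|^2$, the space $\mathcal N$ is that of Chern and Moser.*

The case $d=1$ is due to Chern and Moser [CM]. Beloshapka [B] constructed formal normal forms for all $d$. Convergent ones were known in special cases, such as codimension 2 in $\mathbb C^4$ [ES].

For general $Q$, Lamel and Stolovitch proved convergence of a partial normal form that leaves an arbitrary function free. They proved convergence of their full normal form under the additional assumption
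$$\Phi_{11}'\Phi_{12}-\Phi_{12}'(Q+\Phi_{11})=0;$$
see [LS, Theorems 2 and 3] and the introduction of the survey [GS]. Theorem B needs no such assumption.

Conditions (N1), (N2) and (N4) are theirs. Conditions (N3) and (N5) replace their diagonal conditions, and I make no claim about convergence for their choice.

## 2. Condition (B)

Recursions like that for $\Gamma_\omega$ go back to Siegel [Si]. Lombardi and Stolovitch [LoS] use an exponential bound on such a recursion as the definition of a Diophantine condition. We determine when the bound holds. The counting argument in the first half of the proof follows Bruno [Br].

**Proposition 1.** *A sequence $\omega\geq1$ satisfies (B) if and only if $\Gamma_\omega(N)\le C^N$ for some $C$.*

*Proof.* Put $a_i=\log\omega_i$ and $g=\log\Gamma_\omega\geq0$. Then
$$g(p)+g(p')+a_{p+p'}\le g(p+p').\tag{2}$$
Condition (B) asks for a summable sequence $c_j\ge0$ such that, for all finite $A$,
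$$\sum_{i\in A}a_i\le\sum_jc_j2^jN_j(A).\tag{3}$$

*Assume (3).* Unfolding the recursion gives a binary tree with $N$ leaves for which $g(N)=\sum_va_{|v|}$. The sum is over all vertices, and the size $|v|$ is the number of leaves of the subtree at $v$.

Join each internal vertex to one child of largest size. This partitions the vertices into paths, and the sizes along each path are distinct. Let $\nu_j$ be the sum, over all paths, of $N_j(\text{set of sizes on the path})$. By (3), $g(N)\le\sum_jc_j2^j\nu_j$.

Fix $j$ and write $[p]=\lfloor p/2^j\rfloor$. We claim that
$$\nu_j\le\max(0,2[N]-1).$$
This is clear for $N=1$. Otherwise let the two subtrees have sizes $p\ge p'$. Then $\nu_j$ is the sum of their two counts and a number $\varepsilon$, where $\varepsilon=1$ if $[N]>[p]$ and $\varepsilon=0$ otherwise. Induction gives three cases.

* If $[p']\ge1$, then $\nu_j\le2[p]+2[p']-1\le2[N]-1$.
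* If $[p']=0$ and $\varepsilon=0$, the bound is inherited from the larger subtree.
* If $[p']=0$ and $\varepsilon=1$, then $\nu_j\le2[p]+1\le2[N]-1$.

This proves the claim, and hence $g(N)\le2N\sum_jc_j$.

*Assume $g(N)=O(N)$.* By (2), the sequence $2^{-j}g(2^j)$ is nondecreasing. Therefore
$$g(2^j)=2^j(\gamma_0+\dots+\gamma_j),\qquad\gamma_j\ge0,\qquad\sum_j\gamma_j<\infty .$$

Let $J_k=[2^k,2^{k+1})$, and first take $A\subset J_k\setminus\{2^k\}$. List $A\cup\{2^k,2^{k+1}\}$ as $n_0<n_1<\cdots$. Iterating (2) gives
$$g(2^{k+1})\ge g(2^k)+\sum_{i\in A}a_i+\sum_tg(n_{t+1}-n_t).$$
The maximal dyadic subintervals $I$ of $J_k$ of length at least 1 that miss $A$ are disjoint, and each lies in some $[n_t,n_{t+1})$. For $j\le k$, those of length at least $2^j$ have total length $2^k-2^jN_j(A)$. By superadditivity,
$$\sum_tg(n_{t+1}-n_t)\ge\sum_Ig(|I|)=\sum_{j\le k}\gamma_j\big(2^k-2^jN_j(A)\big).$$
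Combining the last two inequalities gives
$$\sum_{i\in A}a_i\le2^{k+1}\gamma_{k+1}+\sum_{j\le k}\gamma_j2^jN_j(A).$$

We also have $a_{2^k}\le2^k\gamma_k$, by (2) for $k\geq1$ and by definition for $k=0$. Every nonempty $A\subset J_k$ has $N_k(A)=1$, so it satisfies (3) with $c_j=2\gamma_j+2\gamma_{j+1}$. For general $A$, sum over $k$, using $N_j(A)=\sum_kN_j(A\cap J_k)$. ∎

Condition (B) is clearly preserved by products. It is also preserved by the shift $\omega_i\mapsto\omega_{i+1}$, because
$$N_j(A+1)\le2N_j(A)+N_{j-1}(A),\qquad N_{-1}:=0.$$
The last term accounts for the possible element $2^j-1$ of $A$.

**Examples.**

1. Bounded sequences satisfy (B), since $N_0(A)=|A|$. Taking $A=\{1,\dots,N\}$ shows that (B) implies $\omega_1\cdots\omega_N\le C^N$. So a nondecreasing sequence satisfies (B) only if it is bounded. Stolovitch's condition is therefore exactly the monotone case of (B).

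2. If $\sum i^{-1}\log\omega_i<\infty$, then (B) holds with $\Omega_j=\prod_{i\in J_j}\omega_i$.

3. Let $\theta$ be a Bruno number, so that its continued fraction denominators satisfy $\sum b_k^{-1}\log b_{k+1}<\infty$. Put $\omega_i=1/\operatorname{dist}(i\theta,\mathbb Z)$ and $E_t=\{i:\log\omega_i>t\}$.

   For $0<p<b_k$ we have $\operatorname{dist}(p\theta,\mathbb Z)>1/(2b_k)$. Hence the points of $E_t\cup\{0\}$ are at least $b_k$ apart when $e^t\ge4b_k$. Put $j(t)=\lfloor\log_2b_k\rfloor$ for $4b_k\le e^t<4b_{k+1}$, and $j(t)=0$ for $e^t<4$. Then $|A\cap E_t|\le N_{j(t)}(A)$. Integrating over $t\ge0$ gives (3), with $\sum c_j=\int_0^\infty2^{-j(t)}dt<\infty$.

4. Polynomial growth together with $\omega_1\cdots\omega_N\le C^N$ does not imply (B). Let $\log\omega_i=k$ for $2^k\le i<2^k+2^k/k$, $k\geq1$, and let $\omega_i=1$ elsewhere. Applied to the $k$th interval, (3) would give
$$1\le k^{-1}\sum_jc_j+\sum_{j\le k}c_j2^{j-k},$$
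whose right side tends to 0.

## 3. Proof of Theorem A

### Part (b)

Let $e$ be the largest of $0$ and the numbers $\langle\alpha\rangle-\delta_j$, over the derivatives $\partial^\alpha F_j$ allowed in $T$. Put
$$q=\max(0,\max_lq_l),\qquad \kappa=q+2e,\qquad k_0=\max(i_0,\kappa).$$
Write $F=P+V$, where the polynomial $P$ consists of the parts of index at most $k_0$. Analyticity gives an expansion
$$W_l(x,\partial P+y)=\sum_\nu c_{l\nu}(x)y^\nu,\qquad\|c_{l\nu}^{[b]}\|\le C^{1+|\nu|+b}.$$

For $N\ge1$ and $i=N+\kappa$, put $w_N=\max_ji^{m_j}\|V_j^{[i+\delta_j]}\|$. Then
$$\|\partial^\alpha V_j^{[i+\delta_j]}\|\le C\,i^{-\sigma_l}w_N\qquad\text{if }|\alpha|\le m_j-\sigma_l.\tag{4}$$

Let $i>k_0$. By triangularity, we may discard the parts of $V$ of index at least $i$ when computing $T_l(F)^{[i+q_l]}$. It is therefore a sum of terms
$$c_{l\nu}^{[b]}\prod_{t=1}^p\partial^{\alpha_t}V_{j_t}^{[i_t+\delta_{j_t}]},\qquad p=|\nu|,\quad k_0<i_t<i,$$
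where
$$0\le b=i+q_l-\sum_t\big(i_t+\delta_{j_t}-\langle\alpha_t\rangle\big)\le i+q+pe-\sum_ti_t.\tag{5}$$

Put $N_t=i_t-\kappa$ and $D=N-\sum_tN_t$. Then $1\le N_t<N$. Also $D\ge0$: this is clear for $p\le1$, and for $p\ge2$ inequality (5) gives
$$D\ge(p-1)\kappa-q-pe=(p-2)(q+e)\ge0.$$
Inequality (5) also gives $b\le D+\kappa+q$. Finally,
$$i=\kappa+D+\sum_tN_t\le(1+\kappa)\,2^{D+p}\prod_ti_t,$$
so $i^{\sigma_l}\prod_t i_t^{-\sigma_l}\le C^{1+p+D}$.

There are at most $C^p$ multi-indices $\nu$ of length $p$. Hence (1), (4) and the bound on $R^i$ give a constant $M$ such that
$$w_N\le\omega'_N\sum_{p\ge0}\ \sum_{\substack{1\le N_t<N\\N_1+\dots+N_p\le N}}M^{1+p+D}\,w_{N_1}\cdots w_{N_p}.\tag{6}$$
This holds trivially when $N+\kappa\le k_0$, since then $w_N=0$.

We now use Siegel's splitting of the majorant. By the implicit function theorem, the equation
$$S=M\left(\frac1{(1-Mt)(1-MS)}-1-MS\right)$$
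has a convergent solution $S=\sum_{N\ge1}S_Nt^N$. Its coefficients satisfy (6) with equality and with $\omega'_N$ replaced by 1.

By (2), every term of (6) satisfies
$$\omega'_N\prod_t\Gamma_{\omega'}(N_t)\le\Gamma_{\omega'}(N).$$
Indeed, for $p\geq1$ the product is at most $\Gamma_{\omega'}(N_1)\Gamma_{\omega'}(N-N_1)$. Induction now gives $w_N\le S_N\Gamma_{\omega'}(N)$, which proves (b).

### Part (a)

Convergence follows from (b), Proposition 1 and the shift invariance of (B).

For the Gevrey estimate, note that $\Gamma_\omega$ is monotone and submultiplicative in $\omega$, and that $(N+\kappa)^s\le(1+\kappa)^sN^s$. For the sequence $N^s$, induction gives $\Gamma(N)\le(N!)^s$, because $p!\,(N-p)!\le(N-1)!$ for $0<p<N$. Now apply (b), and Proposition 1 to the shift of $\eta$.

### Part (c)

Let the diffeomorphisms $x+F(x)$, with $F=O(x^2)$, act by pull-back on pairs
$$(A_1(x)\,dx,\ A_2(x)\,dx^2),\qquad A_1(0)=A_2(0)=1.$$
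Thus $A_l\mapsto(1+F')^lA_l(x+F)$. This is a regular, filtering, analytic differential action of order 1 in the sense of [S]. It has $q=0$ and $\mathcal SF=(F',2F')$.

For $i\ge1$, define
$$\ell_i(b_1,b_2)=b_1-\omega_i(b_2-2b_1).$$
Since $\ell_i(1,2)=1$, the space $(\ker\ell_i)x^i$ is a complement to the image of $\mathcal S$ in degree $i$. Use these complements as the normal form. Then $R^i$ sends $(b_1,b_2)x^i$ to $\ell_i(b_1,b_2)x^{i+1}/(i+1)$. With the maximum norm on pairs, $\|R^i\|=(1+3\omega_i)/(i+1)$, which lies in the stated range.

We normalize the pair $(dx,(1+x)dx^2)$. With $y=F'=\sum_{i\geq1} y_ix^i$, the normalization equations are
$$y_i=\omega_i\cdot\big(\text{coefficient of }x^i\text{ in }y^2+(1+y)^2(x+F)\big).$$
All coefficients are nonnegative, $y_1=\omega_1$, and $y_N\ge\omega_Ny_py_{N-p}$ for $0<p<N$. Hence $y_N\ge\Gamma_\omega(N)$.

If (B) fails, Proposition 1 shows that $y$ diverges. So do $F$ and the first component $(1+y)dx$ of the normal form. ∎

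### An example with small divisors

Consider the semilinear Goursat problem
$$\partial_1\partial_2F=W(x,F,\nabla F),\qquad F(t,t)=F(\lambda t,t)=0,$$
where $W$ is analytic, $\lambda=e^{2\pi\sqrt{-1}\theta}$ and $\theta$ is irrational. Small divisors in such problems were studied by Leray and Yoshino; see [Y]. Take $\delta=0$, $q=-2$, $m=1$, $\sigma=0$ and $i_0=1$.

Termwise integration of a polynomial of degree $i-2$ in both variables has norm at most $1/(i-1)$. The boundary conditions are restored by adding a combination of $x_1^i$ and $x_2^i$, which requires solving a system with determinant $1-\lambda^i$. Hence $\omega_i=C/\operatorname{dist}(i\theta,\mathbb Z)$ is a loss sequence, and Theorem A gives an analytic solution for every Bruno number $\theta$.

## 4. Proof of Theorem B

The conjugacy equation involves $u$-derivatives of all orders. We change unknowns so that its part of degree at most 6 in $(z,\bar z)$ becomes a closed system of the form (1), with mixed orders and bounded losses. The implicit function theorem then gives the rest of $H$.

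### 4.1 An estimate

The following Nullstellensatz argument is classical for overdetermined systems; compare [Sm].

**Lemma 2.** *Let $P(\xi)$ be a matrix of homogeneous polynomials of degree $m$, injective for every $\xi\in\mathbb C^d\setminus\{0\}$. There is $c>0$ such that*
$$\|P(\partial_u)X\|\ge c\,k^m\|X\|$$
*for all homogeneous vector polynomials $X(u)$ of sufficiently large degree $k$.*

*Proof.* The maximal minors of $P$ have no common zero outside $0$. By the Nullstellensatz and Cramer's rule, there is $N$ such that
$$\xi^\gamma I=B_\gamma(\xi)P(\xi)\qquad(|\gamma|=N),$$
with $B_\gamma$ homogeneous of degree $N-m$. Euler's identity gives
$$k(k-1)\cdots(k-N+1)\,X=\sum_{|\gamma|=N}\frac{N!}{\gamma!}\,u^\gamma B_\gamma(\partial_u)P(\partial_u)X.$$
The right side has norm at most $Ck^{N-m}\|P(\partial_u)X\|$. ∎

The lemma applies to $\Delta^3$ acting on $\mathbb C^d$-valued functions $\beta(u)$, to $\Delta^2K$ acting on $f_0$, and to $\Delta K$ acting on $f_1$. Indeed, their symbols are
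$$(\xi\cdot Q)^3,\qquad(\xi\cdot Q)^2K,\qquad(\xi\cdot Q)K.$$
The map $K$ is injective because the $Q_j$ have no common kernel. For complex $\xi\ne0$, the polynomial $\xi\cdot Q$ is nonzero because the $Q_j$ are real-valued and linearly independent.

### 4.2 The linear problem

We have $L_{00}=-\operatorname{Im}g_0$ and $L_{10}=\frac i2g_1+\overline{Kf_0}$. Call $(f,g)$ *reduced* if both vanish. This means
$$g=\beta+2iQ(z,\bar f_0)+h,\qquad h=\sum_{k\ge2}h_k,\tag{7}$$
where $\beta(w)$ has real coefficients and $\bar f_0$ denotes the series with conjugated coefficients.

For a reduced pair, write $Kf_1=X+iY$ with $X,Y$ real. Expanding $e^{i\Delta}$ gives
$$\begin{gathered}
L_{k0}=\tfrac i2h_k\quad(k\ge2),\qquad L_{k1}=Kf_k-\tfrac12\Delta h_{k-1}\quad(k\ge3),\\
L_{21}=Kf_2-2i\Delta\overline{Kf_0},\qquad L_{32}=i\Delta Kf_2,\\
L_{11}=2X-\Delta\beta,\qquad L_{22}=-2\Delta Y,\qquad L_{33}=\tfrac16\Delta^3\beta-\Delta^2X.
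\end{gathered}\tag{8}$$
Consequently
$$\begin{aligned}
L_{33}+\tfrac12\Delta^2L_{11}&=-\tfrac13\Delta^3\beta,\\
L_{23}+i\Delta L_{12}&=-2\Delta^2Kf_0,\\
L_{22}+i\Delta L_{11}&=2i\Delta Kf_1-i\Delta^2\beta.
\end{aligned}\tag{9}$$

For $\Phi,T\in\mathcal P$, assign *types* as follows.

| object | $\beta$ | $f_k$ | $g_k,\ h_k$ | $\Phi_{kl},\ T_{kl}$ |
|---|---|---|---|---|
| type | $0$ | $k+1$ | $k$ | $k+l$ |

An object of type $t$ has *level* $\ell=\lfloor t/2\rfloor$. Its part of degree $k$ in $u$ has *index* $\mu=t+2k$. The operator $L$ preserves the index.

For an object $U$ of type at most 6 and index $\mu$, put
$$|U|=\mu^{-\ell}\|U\|.$$
Here $\|\cdot\|$ is the Bombieri norm in $u$, with the Fischer norm on the coefficients. On each space of fixed bidegree and index, it is a constant multiple of the full Fischer norm. For a collection of objects, take the maximum.

**Lemma 3.** *Let $T\in\mathcal P$ have index $\mu$, with $T_{00}=T_{10}=0$. There is a reduced pair $(f,g)$ of index $\mu$ such that $\Phi=T+L(f,g)\in\mathcal N$.*

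*For $\mu$ larger than some $\mu_0(Q)$, this pair is unique. The parts of $U=(\beta,f,h,\Phi)$ of type at most 6 then depend linearly on those of $T$, and*
$$|U_{\le6}|\le C\,|T_{\le6}|$$
*with $C$ independent of $\mu$.*

*Proof.* By (8) and (9), conditions (N5), (N4), (N3), (N1), (N2) are successive equations for $\beta$, $f_0$, $f_1$, the $h_k$, and the $f_k$ with $k\geq2$. Each has the form
$$A^*(Ax+y)=0,$$
where $y$ is already known and $A$ is a nonzero multiple of $\Delta^3$, $\Delta^2K$, $\Delta K$, $I$ or $K$, respectively.

Such an equation says that $Ax$ is the orthogonal projection of $-y$ onto $\operatorname{im}A$. It is always solvable, and $\|Ax\|\le\|y\|$. We can take $\beta$ real because $\Delta$ and $\Delta^*$ commute with conjugation.

For large $\mu$, Lemma 2 makes every $A$ injective and gives
$$\begin{aligned}
\mu^3\|\beta\|&\le C\big(\|T_{33}\|+\mu^2\|T_{11}\|\big),\\
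\mu^2\|f_0\|&\le C\big(\|T_{23}\|+\mu\|T_{12}\|\big),\\
\mu\|f_1\|&\le C\big(\|T_{22}\|+\mu\|T_{11}\|+\mu^2\|\beta\|\big).
\end{aligned}$$
Thus $|\beta|,|f_0|,|f_1|\le C|T_{\le6}|$.

The operator $K$ preserves type and is bounded above and below. The operator $\Delta$ raises the level by 1 and has norm $O(\mu)$, so it is bounded for $|\cdot|$. Now (8) gives the required bounds for $h_2,\dots,h_6$, and then for $f_2,\dots,f_5$. The bound for $\Phi=T+L(f,g)$ follows. ∎

### 4.3 The formal statements

Put $\varphi=Q+\tilde\Phi$, $Z=(z,w)$ and $\varrho(Z,\bar Z)=\varphi(z,\bar z,u)-v$. Then $H(M_\Phi)=M_{\tilde\Phi}$ means that
$$E:=\varrho(H,\bar H)\big|_{w=u+i(Q+\Phi)}$$
vanishes. Counting weights as in [CM] gives
$$E^{[\mu]}=L(f^{[\mu-1]},g^{[\mu]})-\Phi^{[\mu]}+(\text{terms determined by lower indices}).\tag{10}$$

The terms of bidegree $(0,0)$ and $(1,0)$ can be removed with $\operatorname{Im}g_0$ and $g_1$. Lemma 3 therefore gives $\mathcal P=\mathcal N+\operatorname{im}L$.

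If $L(f,g)\in\mathcal N$, then $(f,g)$ is reduced, and Lemma 3 with $T=0$ shows that it vanishes in indices above $\mu_0$. Hence $\ker L$ and $\mathcal N\cap\operatorname{im}L$ are finite-dimensional. Let $\mathcal N_0$ be the orthogonal complement of the latter in $\mathcal N$. Induction on $\mu$ in (10) gives the formal normalizations into $\mathcal N_0$, with one free element of $\ker L$ of index $\mu$ at each step.

Suppose $d=1$ and $Q=\sum\pm|z_j|^2$. Then $K$ maps onto the series linear in $\bar z$, and $\Delta^*=u\operatorname{tr}$, where $\operatorname{tr}$ is the adjoint of multiplication by $Q$. Separating real and imaginary parts, (N3) becomes
$$\operatorname{tr}\Phi_{22}=0,\qquad \operatorname{tr}(Q\,\partial_u\Phi_{11})=0.$$
The second equation means $\partial_u\Phi_{11}=0$, that is, $\Phi_{11}=0$. The other conditions become $\Phi_{k0}=\Phi_{k1}=0$ and $\operatorname{tr}^2\Phi_{23}=\operatorname{tr}^3\Phi_{33}=0$. These are the Chern–Moser conditions.

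### 4.4 Convergence of the parts of type at most 6

For $p=(a,\bar a,b)$, put
$$Z(p)=(a,\,b+i\varphi(p)),\qquad\Lambda(p)=2i\,(I-i\varphi_u(p))^{-1}\varphi_z(p).$$
For real $b$, the point $Z(p)$ lies on $M_{\tilde\Phi}$, and the complex tangent space there is the graph of $\Lambda(p)$:
$$\varrho_z+\varrho_w\Lambda(p)=0.\tag{11}$$

Let $U=(\beta,f,h,\Phi)$ be any formal collection with indices at least 3, with $\beta$ real and $h,\Phi=O(|z|^2)$. Define
$$p(w)=(f_0(w),\bar f_0(w),w+\beta(w)),\qquad\hat z=z+f(z,w)-f_0(w),$$
$$H_U=Z(p(w))+\big(\hat z,\ \Lambda(p(w))\hat z+h\big).\tag{12}$$
Let $E(U)$ be the series $E$ formed from $H_U$ and $\Phi$, and put
$$T(U)=E(U)+\Phi-L\big(f,\ \beta+2iQ(z,\bar f_0)+h\big).$$

Every formal normalizing map has the form (12). Indeed, $\Phi_{00}=0$ says that $H(0,u)\in M_{\tilde\Phi}$, and $\Phi_{10}=0$ says that $H_z(0,u)$ takes values in the complex tangent space.

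**Claim 1.** *$T$ is triangular for the index.*

We have $H_U=(z+f,w+g)$ with $g=\beta+i\varphi(p)+\Lambda(p)\hat z+h$. Change $U$ in indices at least $\mu$, so that $f$ changes in weights at least $\mu-1$.

Since $f$ has weight at least 2 and $\tilde\Phi$ has weight at least 3, both $\varphi(p)$ and $\Lambda(p)\hat z-2iQ(z,\bar f_0)$ change only in weights greater than $\mu$. So $g^{[\mu]}$ agrees with (7), up to terms determined by lower indices. Now apply (10).

**Claim 2.** *We have $T(U)=O(|z|^2)$. For $e\geq2$, its part of degree $e$ in $(z,\bar z)$ is an analytic function of $u$ and of the derivatives $\partial_u^\alpha X$, where $X$ is an unknown of type at most $e$ and*
$$|\alpha|\le\lfloor e/2\rfloor-\ell(X).\tag{13}$$

Set $w=u+iv$ with $v=Q+\Phi=O(|z|^2)$. Write $H_U(z,w)-Z(p(u))=Y_1+Y_2$, where
$$\begin{aligned}
Y_1&=\big(\hat z,\ \Lambda(p(u))\hat z\big)=O(|z|),\\
Y_2&=Z(p(w))-Z(p(u))+\big(0,\ [\Lambda(p(w))-\Lambda(p(u))]\hat z+h\big)=O(|z|^2).
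\end{aligned}$$
Expand $\varrho$ at $Z(p(u))$. By (11), the linear term annihilates $Y_1$. Hence
$$E(U)=2\operatorname{Re}(\varrho_ZY_2)+\big(\text{terms of degree}\ge2\text{ in }Y_1+Y_2\text{ and its conjugate}\big),$$
with coefficients analytic in $p(u)$. In particular $E(U)=O(|z|^2)$, and every occurrence of $\hat z$ or its conjugate is multiplied by a factor $O(|z|)$.

Next expand every function of $w$ at $u$. Each derivative $\partial_u^\alpha$ comes with a factor $v^\alpha=O(|z|^{2|\alpha|})$. Therefore, in degree $e$:

* $\partial^\alpha\beta$ and $\partial^\alpha f_0$ occur only if $e\ge2|\alpha|$;
* $\partial^\alpha f_k$, for $k\ge1$, occurs only if $e\ge k+1+2|\alpha|$;
* $\partial^\alpha h_k$ occurs only if $e\ge k+2|\alpha|$;
* $\Phi_{kl}$ occurs only undifferentiated, and only if $e\ge k+l$.

Each of these inequalities implies (13). The dependence is analytic in $u,\beta,f_0,\bar f_0$, which vanish at $0$, and polynomial in the other arguments. The linear terms $\Phi$ and $L$ obey the same restrictions. This proves Claim 2.

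Now fix a formal normalizing pair $(H,\Phi)$, with corresponding $U$. Since $E(U)=0$, we have
$$\Phi=T(U)+L\big(f,\ \beta+2iQ(z,\bar f_0)+h\big)\in\mathcal N.$$
Take as unknown functions of $u$ the real coordinates of the coefficients of $U_{\le6}$. By Lemma 3 and the two claims, they satisfy a system (1) with the following data.

* The variables are $u_1,\dots,u_d$, each of weight 2.
* An unknown of type $t$ has $\delta_j=-t$ and $m_j=3-\lfloor t/2\rfloor$.
* A component of $T$ of type $e\leq6$ has $q_l=-e$ and $\sigma_l=3-\lfloor e/2\rfloor$.
* The integer $i_0\ge\mu_0$ is large enough to fix the 3-jets at $0$, and the prescribed parts are those of $U$.

Condition (13) is exactly $|\alpha|\le m_j-\sigma_l$. The estimate of Lemma 3 is exactly $\|R^\mu_{jl}\|\le C\mu^{\sigma_l-m_j}$. By Theorem A, $U_{\le6}$ converges. In particular $\Phi_{11}$ converges, and by (12) so do $H(0,w)$ and $H_z(0,w)$.

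### 4.5 Convergence of $H$

Write $H=(H^1,H^2)$ and replace $\bar z$ by an independent variable $\zeta$. Then
$$\varrho\big(H(z,u+iv),\bar H(\zeta,u-iv)\big)=0,\qquad v=Q(z,\zeta)+\Phi(z,\zeta,u).\tag{14}$$
By (N1), $v=0$ at $\zeta=0$, so
$$\varrho\big(H(z,u),\bar H(0,u)\big)=0.\tag{15}$$
Since $\bar H(0,u)$ converges, the implicit function theorem gives
$$H^2(z,u)=\Theta(H^1(z,u),u),$$
where $\Theta$ converges and $\Theta(X,0)=O(|X|^3)$.

Let $V(z,u)=\partial_\zeta v|_{\zeta=0}$. Differentiate (14) in $\zeta$ at $\zeta=0$, and eliminate $\varrho_ZH_w$ using the $u$-derivative of (15). This gives
$$2i\,\varrho_{\bar Z}\,\bar H_w(0,u)\,V=\varrho_{\bar Z}\,\bar H_\zeta(0,u),$$
where $\varrho_{\bar Z}$ is evaluated at $(H(z,u),\bar H(0,u))$. The matrix multiplying $V$ is the identity at the origin. Hence $V=\Xi(H^1(z,u),u)$ with $\Xi$ convergent. Since $\bar H_\zeta(0)=(I,0)$,
$$\Xi(X,0)=K_0X+O(|X|^2),\qquad\text{where } K_0X=Q(X,\cdot).$$

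On series linear in $\bar z$, the operator $K^*$ acts coefficientwise as $K_0^*$. So (N1) and (N2) give
$$K_0^*\,\Xi(H^1(z,u),u)=K^*(Q+\Phi_{11}).$$
The right side converges, and $K_0^*K_0$ is invertible. By the implicit function theorem $H^1$ converges, and hence so does $H^2$. Finally, $M_\Phi=H^{-1}(M_{\tilde\Phi})$ is real-analytic, so $\Phi$ converges. ∎
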